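\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prb}[thm]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vv}{\mathbf{v}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Virtually Haken surgeries with covers of logarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, if $M$ is a hyperbolic knot manifold, then all but finitely many Dehn fillings $M(\alpha)$ have a Haken cover of degree at most $C\log|\alpha|$. The logarithm is the true order of growth, already for the figure-eight knot.

The bound comes from a covering theorem. Any finite cover of $\partial M$ with no short essential curve is induced, on every boundary component, by a cover of $M$ whose degree is larger only by a bounded factor.

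We also treat manifolds with several cusps, and deduce that closed hyperbolic 3-manifolds of bounded volume have Haken covers of degree polynomial in their diameter.
\end{abstract}

\maketitle

\section{Introduction}

All 3-manifolds here are compact, connected and orientable. Such a manifold is called \textit{Haken} when it is irreducible and carries an orientable essential surface. Agol \cite{A1} settled Waldhausen's Conjecture by proving that every closed hyperbolic 3-manifold $N$ has a finite Haken cover, and even a finite cover whose fundamental group maps onto the free group $F_2$. Let $h(N)$ be the least degree of a cover of the first kind, and $h^*(N)$ the least degree of one of the second kind. Then $h(N)\le h^*(N)$. In \cite{A2}, Agol asks for a bound on $h(N)$ in terms of the complexity of $N$.

Let $M$ be a 3-manifold whose boundary consists of tori $T_1,\dots,T_c$, $c\ge1$, and whose interior has a complete hyperbolic metric of finite volume. We call $M$ a \textit{cusped hyperbolic manifold}, or a \textit{hyperbolic knot manifold} if $c=1$. We fix an identification of $P_l=\pi_1T_l$ with $\Z^2$, and write $|\cdot|$ for the Euclidean norm. A \textit{slope} is a primitive vector up to sign, and $M(\alpha_1,\dots,\alpha_c)$ is the Dehn filling along slopes $\alpha_l\in P_l$. For fillings, Agol's question takes the following form.

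\begin{prb}
Let $M$ be a hyperbolic knot manifold. How fast can $h(M(\alpha))$ grow with $|\alpha|$?
\end{prb}

Before Agol's theorem, Haken covers of fillings were constructed under various hypotheses in \cite{B}, \cite{CL}, \cite{BZ}, \cite{DT} and \cite{CW}. Masters \cite{Ma} did this for all but finitely many fillings on each of a large class of once-punctured torus bundles. The covers in \cite{CL} and \cite{Ma} are cyclic over a fixed manifold, and their degrees grow linearly with $|\alpha|$.

Our main result produces small covers of $M$ with prescribed boundary.

\begin{thm}\label{main}
Let $M$ be a cusped hyperbolic manifold. There are constants $L$ and $C$ with the following property. For each $l$, let $\Lambda_l\subset P_l$ be a finite-index subgroup with no non-zero vector of length at most $L$. Then $M$ has a connected cover $\widetilde M$, of degree at most $C\prod_l[P_l:\Lambda_l]$, such that:

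a. every component of $\partial\widetilde M$ over $T_l$ is the cover of $T_l$ corresponding to $\Lambda_l$;

b. some surjection $\pi_1\widetilde M\to F_2$ kills all peripheral subgroups.
\end{thm}

Every long slope $\alpha$ lies in such a subgroup of index $O(\log|\alpha|)$. Thus we obtain:

\begin{thm}\label{fill}
Let $M$ be a cusped hyperbolic manifold. There are constants $L$ and $C$ such that, if $|\alpha_l|>L$ for all $l$, then
$$h^*(M(\alpha_1,\dots,\alpha_c))\le C\prod_{l=1}^c\log|\alpha_l|.$$
In particular, if $M$ is a hyperbolic knot manifold, then $M(\alpha)$ has a Haken cover of degree at most $C\log|\alpha|$ for all but finitely many $\alpha$.
\end{thm}

\noindent\textit{Remarks:}\\
1. The degree of $\widetilde M$ is divisible by each index $[P_l:\Lambda_l]$. So Theorem \ref{main} is optimal, up to the constant, when $c=1$ or when the indices are pairwise coprime. We have not computed the constants.\\
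2. Without a bound on the degree, part a is known. For subgroups of suitable fixed sublattices it is the 3-dimensional Cusp Covering Conjecture of Behrstock and Neumann \cite{BN}, a consequence of Wise's work \cite{Wi}. In general it follows from the residual finiteness of long group-theoretic fillings; see \cite{GM} and \cite{EG}.

\medskip
For knot manifolds the logarithm cannot be improved. We can also say how often a large cover is needed. Densities of sets of slopes are measured in the discs $|\alpha|\le x$, as $x\to\infty$. A knot manifold is \textit{small} if it contains no closed essential surface.

\begin{thm}\label{sharp}
Let $M$ be a small hyperbolic knot exterior in $S^3$, for example that of the figure-eight knot. There are constants $c_1,c_2>0$ such that:

a. for large $x$, the maximum of $h(M(\alpha))$ over the hyperbolic fillings with $|\alpha|\le x$ lies between $c_1\log x$ and $c_2\log x$;

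b. for large $n$, the slopes with $h(M(\alpha))>n$ have lower density at least $e^{-c_2n}$ and upper density at most $e^{-c_1n}$.

The two upper bounds hold for every hyperbolic knot manifold.
\end{thm}

Finally, we obtain a polynomial bound for manifolds of bounded volume.

\begin{thm}\label{volume}
For each $V$ there is a constant $C_V$ such that every closed hyperbolic 3-manifold $N$ of volume at most $V$ satisfies
$$h^*(N)\le C_V(1+\diam N)^V.$$
\end{thm}

According to White \cite{Wh}, $\diam N$ is at most a universal constant times the length of any presentation of $\pi_1N$. So the bound in Theorem \ref{volume} is also polynomial in the number of tetrahedra of any triangulation of $N$.

\medskip
\noindent\textit{IDEA OF PROOF}\\
We follow the outline of Agol's gluing argument \cite{A1}. We cut $M$ along closed immersed surfaces, called walls, take many copies of the pieces, color the walls, and glue along one color at a time. The pieces containing the cusps are given the prescribed shape at the outset. Before each gluing one must pass to a cover in which the faces match. Agol obtains this cover from Wise's Malnormal Special Quotient Theorem. We use instead a cocycle supported near the walls being glued, based on the canonical completion of Haglund and Wise \cite{HW1}. It leaves the cusps alone, and its degree depends only on the size of the faces.

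The main difficulty is that an arbitrary gluing makes the later faces as large as the cusps. To prevent this we spread the pieces over a grid, and match only faces which lie in the same boxes of several staggered partitions of the grid. This requires exactly as many faces on one side of a wall as on the other, box by box. The counts may disagree, but the errors come from the sides of the boxes, and they cancel when we add the mirror images of the whole arrangement. Some such device is needed: the boundary tori of a cover sum to zero in homology, so they cannot all map to a torus with degree one.

\medskip
\noindent\textit{A QUESTION}\\
With several cusps our bound is a product, and we do not know its true order.

\medskip
\noindent\textbf{Question:} Is $h(N)$ bounded by a linear function of $\diam N$, among closed hyperbolic 3-manifolds of bounded volume?

\medskip
\noindent\textit{PLAN OF PAPER}\\
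Section 2 sets up the walls, and contains most of what we need from the literature. Section 3 describes a single gluing step. Theorem \ref{main} is proved in Section 4. In Section 5 we choose subgroups containing a given slope, and prove Theorem \ref{fill}. Section 6 treats knots in $S^3$, and Section 7 treats manifolds of bounded volume.

\section{Wall conventions}

Let $G=\pi_1M$. Using the surfaces of Cooper and Futer \cite{CF}, Einstein and Groves \cite[Theorem 3.1 and its proof]{EG} show the following. The group $G$ acts cocompactly on the CAT(0) cube complex $X$ dual to finitely many closed quasi-Fuchsian surfaces. Each $P_l$ fixes a point, and each cell stabilizer is finite or has finite index in a conjugate of some $P_l$.

A hyperplane stabilizer contains one of these surface groups with finite index. So it is convex cocompact, and has no parabolics. Since $G$ is torsion-free, it follows that $G$ permutes the cubes of positive dimension freely. In particular no non-trivial element fixes two vertices. Hence $P_l$ is the stabilizer of a vertex $x_l$, and all vertices outside the orbits $Gx_l$ have trivial stabilizer.

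\begin{pro}\label{K}
There is a normal subgroup $K$ of $G$ such that:

a. $K\cap P_l=1$ for all $l$;

b. $K$ meets the stabilizer of each hyperplane in a subgroup of finite index which preserves its sides;

c. if $U\ne U'$ are hyperplanes, and $e$ is an edge such that each of $U,U'$ crosses a square containing $e$, then no $K$-translate of $U$ equals $U'$; and if moreover $U\cap U'=\emptyset$, then no $K$-translate of $U$ meets $U'$.
\end{pro}

\begin{proof}
By \cite[Theorem 17.14]{Wi}, some finite-index normal subgroup $G'$ of $G$ is the fundamental group of a compact special cube complex. By \cite[Theorem 1.1]{SW}, the maximal parabolic subgroups and the convex cocompact subgroups of $G'$ are \textit{convex}: they act cocompactly on convex subcomplexes of the universal cover. We use two facts about convex subgroups of $G'$.
\begin{enumerate}
\item[(i)] The product of two of them is closed in the profinite topology \cite[Theorem A.1]{OR}.
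\item[(ii)] If $P$ and $H$ are convex, and $P$ meets every conjugate of $H$ trivially, then there are a finite-index normal subgroup $\dot G\subset G'$ and a homomorphism $\dot G\to P$ which is the identity on $P\cap\dot G$ and kills $gHg^{-1}\cap\dot G$ for all $g\in G'$ \cite[Theorem 1.6]{S}.
\end{enumerate}

By (i), double cosets of convex cocompact subgroups are closed in $G$. Each edge of $X$ lies in finitely many squares, so there are finitely many orbits of pairs $(U,U')$ as in c. The set $\{g:gU=U'\}$ is empty or a coset of the stabilizer of $U$. The set $\{g:gU\cap U'\neq\emptyset\}$ is a finite union of double cosets of hyperplane stabilizers, since $G$ has finitely many orbits of squares. The elements which preserve $U$ and exchange its sides form at most one coset of a convex cocompact subgroup. Therefore some finite-index normal subgroup $G_0\subset G$ satisfies b and c.

Let $H_1,\dots,H_m$ represent the $G'$-conjugacy classes of hyperplane stabilizers in $G'$. Each $H_s$ has a closed round disc $O_s$ in its domain of discontinuity which is disjoint from its other translates. Conjugating by high powers of loxodromics of $G'$ with repelling points inside the $O_s$, we may assume that the complements of the $O_s$ have disjoint closures. By Klein's combination theorem, the $H_s$ then generate a convex cocompact group $H$.

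Apply (ii) to $P_l\cap G'$ and $H$, for each $l$, and shrink $G_0$ so that it lies in each resulting $\dot G$. Let $K$ be generated by the stabilizers in $G_0$ of all hyperplanes. Then $K$ is normal in $G$, and satisfies b and c. It is killed by each homomorphism from (ii), which gives a.
\end{proof}

We now replace the 2-skeleton of $X$ by a locally finite complex. Replace each vertex $gx_l$ by a \textit{plane}: a square-tiled copy of $\mathbb R^2$ with vertex set $gP_l$. Attach the edges which ended at $gx_l$ to vertices of this plane. At each corner of a square at $gx_l$, insert an edge path in the plane. These choices can be made equivariantly. The result $\widetilde Z$ is simply connected, and $G$ acts on it freely and cocompactly. Put
$$Z=\widetilde Z/K,\qquad \G=G/K,\qquad \overline Z=Z/\G .$$
Finite covers of $M$ correspond to finite covers of $\overline Z$, and their boundary components correspond to the tori covered by planes. By Proposition \ref{K}a, the planes embed in $Z$.

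Edges of $Z$ lying in planes are called \textit{flat}. The other edges are the edges of $X/K$. The 2-cells of $Z$ are flat squares and \textit{polygons}, one polygon for each square of $X/K$. Let $E$ be the number of oriented edges of $\overline Z$, and let $B(z,r)$ be the subgraph of $Z$ spanned by the vertices within distance $r$ of $z$ in the 1-skeleton.

A \textit{wall} is a hyperplane $W$ of $X/K$. By Proposition \ref{K} it is compact and two-sided, and does not cross itself. Its fundamental group contains a closed hyperbolic surface group with finite index. The vertices of $W$ are the edges $e$ of $Z$ dual to it. We name the sides of $W$ arbitrarily, and write $e^-,e^+$ for the ends of $e$. An edge of $W$ from $e$ to $e'$ is a polygon. The boundary of this polygon consists of $e$, $e'$, and two \textit{side paths}, from $e^\pm$ to $e'^\pm$. Each side path has a single non-flat edge, dual to the other wall $U$ through the polygon.

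Let $R_W$ be the right-angled Coxeter group with a generator $s_U$ for each wall $U$ crossing $W$, where $s_U$ and $s_{U'}$ commute if $U$ crosses $U'$. We \textit{tag} the edge of $W$ just described by $s_U$. By Proposition \ref{K}c and the CAT(0) condition, we have:
\begin{itemize}
\item[$(*)$] The edges leaving a vertex of $W$ have distinct tags. If two of these tags commute, then the two edges are sides of a square of $W$, whose opposite sides have equal tags.
\end{itemize}
Reading tags defines a homomorphism $\pi_1W\to R_W$. The next lemma is a form of the canonical completion \cite{HW1}.

\begin{lem}\label{completion}
Delete from the 1-skeleton of $W$ all edges with tags in some set, and let $F$ be a component of what remains. Let $\widehat F\to F$ be a covering of graphs, in which the boundaries of squares of $W$ lying in $F$ lift to closed loops. Then $R_W$ acts on the vertices of $\widehat F$, in such a way that the lift at $y$ of a path with tags $s_1,\dots,s_m$ ends at $ys_1\cdots s_m$. In particular $\pi_1W\to R_W$ is injective.
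\end{lem}

\begin{proof}
Let $s$ exchange the ends of each edge tagged $s$, and fix the other vertices. Suppose that $s$ and $t$ are distinct commuting generators. If $y$ meets edges with both tags, then $yst=yts$ by $(*)$. If $y$ meets an $s$-edge but no $t$-edge, then $ys$ meets no $t$-edge either, by $(*)$, so $yst=ys=yts$. If $y$ meets neither, it is fixed by both. For the last claim, take the 1-skeleton of the universal cover of $W$.
\end{proof}

\section{Labels and partial covers}

Let $N(W)\subset Z$ be the union of the edges dual to $W$ and the polygons crossed by $W$. Let $N^+(W)$ be the union of $N(W)$ and the sets $N(U)$, for $U$ crossing $W$. Fix $D\geq 1$ bounding the diameters of all the $N^+(W)$. Distinct walls $W,W'$ are \textit{neighbors} if $N^+(W)$ meets $N^+(W')$. Let $\Delta$ bound the number of neighbors of a wall. Let $N^*(W)$ be the union of the $N(U)$ over the walls $U$ at most two steps from $W$ in the neighbor relation. Then
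\begin{equation}\label{near}
N^*(W)\subset B(x,3D)\qquad\text{for every vertex }x\in N^+(W).
\end{equation}

A \textit{labeling} of a set of vertices is an injection into $\{1,\dots,q\}$. We want to color the walls by a local rule, using far fewer colors than labels. We use the method of Cole and Vishkin \cite{CV}.

\begin{lem}\label{color}
There are integers $q,k$, and a $\G$-invariant rule which assigns a color in $\{1,\dots,k\}$ to a wall $W$ together with a labeling of $N^*(W)$, such that:

a. neighbors $W,W'$ receive distinct colors from any labeling of $N^*(W)\cup N^*(W')$;

b. every ball of radius $2(k+3)D$ in $Z$ has at most $q$ vertices.
\end{lem}

\begin{proof}
An oriented edge in a labeled region is determined by its $\G$-orbit and the label of its initial vertex. Order these $Eq$ pairs, and let $\chi_0(U)$ be the least one occurring among the edges dual to $U$. Distinct walls get distinct values.

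Suppose that $\chi_t$ takes at most $m$ values, written in binary, and distinguishes neighbors. For each neighbor $U'$ of $U$, record the first place at which $\chi_t(U)$ and $\chi_t(U')$ differ, together with the digit of $\chi_t(U)$ in that place. Let $\chi_{t+1}(U)$ be the set of these records. The record which $U'$ makes for $U$ cannot belong to $\chi_{t+1}(U)$, so $\chi_{t+1}$ distinguishes neighbors. It takes at most $(2\lceil\log_2m\rceil+1)^\Delta$ values.

The color is $\chi_2$. Thus $k=O((\log\log q)^\Delta)$. A ball of radius $r$ has at most $(E+1)^r$ vertices, so b holds when $q$ is large.
\end{proof}

We fix these choices, and set $r_j=(k-j+3)D$ for $0\le j\le k$.

A \textit{partial cover of level $j$} is a graph $Y$ with a $\G$-action, a locally injective equivariant graph map $\pi:Y\to Z^{(1)}$, and an equivariant choice of labeling $\lambda_v$ of $B(\pi v,r_j)$ for each vertex $v$, such that:
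\begin{enumerate}
\item[(P1)] if $v,v'$ are adjacent, then $\lambda_v$ and $\lambda_{v'}$ agree where both are defined;
\item[(P2)] an oriented edge leaving $\pi v$ lifts at $v$ if and only if it is flat, or its wall has color at most $j$ according to $\lambda_v$;
\item[(P3)] every lift to $Y$ of the boundary path of a 2-cell, from any starting point, is closed.
\end{enumerate}
The graph $Y$ need not be connected. A partial cover of level $k$ is the 1-skeleton of a covering space of $Z$. By (P1) and \eqref{near}, the labeling of $N^*(W)$, and hence the color of $W$, is constant along any path of $Y$ lying over $N^+(W)$.

\medskip
\noindent\textit{The cocycle of a color.}
A \textit{marked wall} is a wall $W$ with a labeling of $N^*(W)$. Since labelings are injective, $\G$ acts freely on marked walls, and there are finitely many orbits. Let $R$ be the direct product of the groups $R_W$, over one marked wall from each orbit. Each marked wall then identifies its $R_W$ with a factor of $R$, in a $\G$-invariant way.

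Fix a color $n$. Consider an edge of $Y$ lying over an edge dual to $U$. The walls crossing $U$ are mutual neighbors, so at most one of them has color $n$, according to the labels at either end of our edge. If $W$ does, let $\sigma_n$ assign to our edge the element $s_U\in R_W\subset R$, using the marking given by these labels. Let $\sigma_n$ be trivial on all other edges, including the flat ones.

The product of $\sigma_n$ around a lifted polygon is trivial. Indeed, opposite non-flat edges receive the same value. If both values are non-trivial, they come from the same marked wall, by Lemma \ref{color}a, and so they commute. Hence, for any finite quotient $Q$ of $R$, we get a partial cover $Y_Q$ of the same level. Its vertices are the pairs $(v,g)$ with $g\in Q$, labeled as $v$ is. An edge $\tilde e$ from $v$ to $v'$ gives edges from $(v,g)$ to $(v',g\sigma_n(\tilde e))$.

\medskip
\noindent\textit{Faces.}
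Let $Y$ have level $j<k$, and put $n=j+1$. Let $S(W)$ be the set of vertices within distance $r_{n}$ of $N(W)$. Since $r_j=r_n+D$, we have
\begin{equation}\label{S}
S(W)\subset B(x,r_j)\ \text{ and }\ N(W)\subset B(z,r_j)\qquad\text{for }x\in N(W),\ z\in S(W).
\end{equation}
A \textit{type} is a pair $(W,\lambda)$, where $\lambda$ is a labeling of $S(W)$ giving $W$ the color $n$. By \eqref{near}, $\lambda$ also colors every wall crossing $W$, with colors other than $n$. Let $W^\lambda$ be the 1-skeleton of $W$, less the edges whose tags have color greater than $n$.

For each sign, consider the pairs $(v,e)$ with $e$ dual to $W$, $\pi v=e^\pm$, and $\lambda_v|_{S(W)}=\lambda$. The side path of an edge of $W^\lambda$ from $e$ to $e'$ lifts at $v$, by (P2). It ends at a vertex $v'$ such that $(v',e')$ is another such pair, by (P1) and \eqref{S}. Joining $(v,e)$ to $(v',e')$ produces a covering graph of $W^\lambda$. Its components are the \textit{faces} of type $(W,\lambda)$ on the $\pm$ side.

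\begin{lem}\label{standard}
Suppose that every component of the preimage in $Y$ of an $r_j$-ball has at most $b$ vertices. Let $Q$ be the quotient of $R$ by the intersection of the kernels of all its actions on at most $bE$ points, and form $Y_Q$ using $\sigma_n$. Let $(W,\lambda)$ be a type, and $F$ a component of $W^\lambda$. Then all faces of $Y_Q$ of this type over $F$, on both sides, are isomorphic finite covers of $F$.
\end{lem}

\begin{proof}
The group $Q$ is finite, since $R$ is finitely generated. Let $F_Q$ be the connected cover of $F$ corresponding to the kernel of $\pi_1F\to R_W\to Q$. The product of $\sigma_n$ along a lifted side path is the corresponding tag. So a face of $Y_Q$ over $F$ is a component of the fiber product of $F_Q$ with a face $\widehat F$ of $Y$. It suffices to show that every loop in $F$ with trivial image in $Q$ lifts to closed loops in $\widehat F$, for then this component is $F_Q$.

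By \eqref{S}, $\widehat F$ has at most $bE$ vertices. A square of $W$ comes from a 3-cube. Its four side paths on one side trace the boundary of the polygon on that side of the cube, up to conjugation and homotopy within planes. So by (P3) its boundary lifts to closed loops in $\widehat F$. Now Lemma \ref{completion} gives an action of $R_W$, and hence of $R$, on the vertices of $\widehat F$. This action factors through $Q$, as required.
\end{proof}

\begin{lem}\label{glue}
Suppose that the faces of $Y$ are paired off $\G$-equivariantly, each with a face of the same type on the other side, by isomorphisms over $W^\lambda$. Whenever $(v,e)$ corresponds to $(v',e)$, join $v$ to $v'$ by a new edge over $e$. Restrict all labels to radius $r_n$. The result is a partial cover of level $n$.
\end{lem}

\begin{proof}
The labels at the ends of a new edge agree on $S(W)$, which contains both their $r_n$-balls. This gives (P1). Each missing edge of color $n$ at a vertex belongs to exactly one face, which gives (P2) and local injectivity. If a lifted polygon contains a new edge, then its other wall has color less than $n$, so the polygon is an edge of $W^\lambda$. The lift is closed because the pairing preserves edges of faces. This gives (P3).
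\end{proof}

\section{Proof of Theorem \ref{main}}

Each $\Lambda_l$ has a positively oriented basis $a_{2l-1},a_{2l}$ whose angle is between $60^\circ$ and $120^\circ$. Let $d=2c$. Divide $\mathbb R^2$ into 36 closed sectors of angle $10^\circ$. There are finitely many ways to choose sectors $A_1,\dots,A_d$ with $a_i\in A_i$, so it is enough to prove the theorem for one such choice, which we fix. We shall construct the covers for all the $\Lambda_l$ at once, by a local rule.

An \textit{alphabet} for the coordinate $i\in\{2l-1,2l\}$ is a finite set with a distinguished letter $0$, in which each letter $x$ has a \textit{value} $\vv(x)\in P_l$. The value of a word is the sum of the values of its letters. The alphabet is \textit{ample} if its values generate $P_l$ as a group, and span a convex cone containing $A_i\setminus\{0\}$ in its interior.

\begin{lem}\label{ample}
Over an ample alphabet, every sufficiently long vector in $A_i\cap P_l$ is the value of a word.
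\end{lem}

\begin{proof}
Any lattice point in the cone is a non-negative integer combination of the values, plus a remainder from a finite set. For some $t$, each remainder is an integer combination with all coefficients at least $-t$. If $a\in A_i\cap P_l$ is long, then $a-t\sum_x\vv(x)$ is in the cone, and the claim follows.
\end{proof}

Given $d$ alphabets, a \textit{text} $w=(w_1,\dots,w_d)$ is a tuple of words indexed by $\Z$, one over each alphabet. A \textit{family of level $j$} consists of $d$ ample alphabets and, for each text $w$, a partial cover $Y(w)$ of level $j$, with a $\G$-invariant \textit{position} $\beta(v)\in\Z^d$ for each vertex $v$. We require the following, with constants $\rho$, $b$, $C_0$ independent of $w$.

\begin{enumerate}
\item[(F1)] (Locality.) The vertices with position $p$ are written $(p,y)$, where $y$ ranges over a $\G$-set. An edge leads from $(p,y)$ to $(p+\delta,y')$, with $\|\delta\|_\infty\le\rho$. This $\G$-set, the images and labels of these vertices, and the data $(\delta,y')$ of the edges leaving them, depend only on the letters $w_i(p_i+s)$ with $|s|\le\rho$.
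\item[(F2)] (Uniformity.) For each $p$ there is a positive integer $\nu(p)$ such that every vertex $z$ of $Z$ has exactly $\nu(p)$ preimages with position $p$. All labelings of $B(z,r_j)$ occur equally often among them.
\item[(F3)] (Boundedness.) Every component of the preimage of an $r_j$-ball has at most $b$ vertices.
\item[(F4)] (Periods.) Suppose that each $w_i$ is the repetition of a word of length $m_i$ and value $a_i$. By (F1), the group $\Gamma=\prod m_i\Z$ acts freely on $Y(w)$ by translating positions. Put $\Lambda_l=\langle a_{2l-1},a_{2l}\rangle$. Then $Y(w)/(\G\times\Gamma)$ has $C_0\prod_l[P_l:\Lambda_l]$ vertices over each vertex of $\overline Z$. Its flat edges over the $l$-th torus form copies of the cover corresponding to $\Lambda_l$.
\end{enumerate}
Note that $\nu$ is bounded, by (F1).

\begin{lem}\label{start}
There is a family of level $0$.
\end{lem}

\begin{proof}
Let $\Pi_l\subset Z$ be the plane preserved by $P_l$, and identify its vertices with $P_l$. The set $\Omega_l$ of vertices within distance $r_0$ of $\Pi_l$ is a free $P_l$-set with finitely many orbits. Write its elements as $(x,u)$, with $x\in P_l$ and $u$ in a finite set. Say that two distinct vertices of $\Omega_l$ \textit{conflict} if they are within distance $2r_0$ in $Z$. There is an $L_0$ such that $|x-x'|\le L_0$ whenever $(x,u)$ and $(x',u')$ conflict.

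Widen each $A_i$ by $10^\circ$ on both sides, and choose an ample alphabet whose values are long vectors in the wider sector. For example, take one vector near each boundary ray, and three of the form $a$, $a+(1,0)$, $a+(0,1)$. The angle from a value in coordinate $2l-1$ to a value in coordinate $2l$ lies between $20^\circ$ and $160^\circ$.

Given a text, put $a(s)=\vv(w_{2l-1}(s))$ and $a'(t)=\vv(w_{2l}(t))$. Define $\Phi:\Z^2\to P_l$ by $\Phi(0,0)=0$ and
$$\Phi(s+1,t)=\Phi(s,t)+a(s),\qquad\Phi(s,t+1)=\Phi(s,t)+a'(t).$$
By the angle condition, the piecewise linear extension of $\Phi$ is proper and injective, and so is a homeomorphism of the plane. Thus the parallelograms $\Phi(s,t)+[0,1)a(s)+[0,1)a'(t)$ tile the plane. If the values are long enough, distinct corners $\Phi(s,t)$ are more than $L_0$ apart. For $p\in\Z^d$, let $n_l(p)=\det(a(p_{2l-1}),a'(p_{2l}))$, the number of lattice points in the corresponding tile.

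Let $o(x)$ be the displacement of $x$ from the corner $\Phi(s,t)$ of its tile. The function $(x,u)\mapsto(o(x),u)$ takes values in a finite set independent of $w$, and distinguishes conflicting vertices. Go through these values in a fixed order, giving each vertex the least number not already used on a conflicting vertex. By Lemma \ref{color}b, this defines a map $\phi_w:\Omega_l\to\{1,\dots,q\}$. It is injective on $r_0$-balls, and its value at a vertex depends only on the tiling within a bounded distance.

Now take copies of the graph $\G\times\Pi_l^{(1)}$, with $\pi(g,x)=gx$. For each permutation $\tau$ of $\{1,\dots,q\}$, and each choice of the $d-2$ coordinates of $p$ other than $p_{2l-1},p_{2l}$, take $\prod_{l'\ne l}n_{l'}(p)$ copies. The position of $(g,x)$ consists of these coordinates and the index $(s,t)$ of the tile containing $x$. Its labeling is $gy\mapsto\tau\phi_w(y)$. To put this in the form (F1), we record $(g,x)$ by $gx$ and $o(x)$.

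For each orbit $\G z$ of vertices outside the planes, fix a labeling $\phi$ of $B(z,r_0)$. For each $\tau$ and $p$, take $\prod_ln_l(p)$ copies of $\G z$, with position $p$ and the translates of $\tau\phi$ as labels.

The union of all these is a partial cover of level 0, satisfying (F1). Condition (F2) holds with $\nu(p)=q!\prod_ln_l(p)$. Condition (F3) holds because each component embeds in $Z$. If $w$ is periodic, then translating the coordinate $2l-1$ or $2l$ by its period acts on each $\G\backslash(\G\times\Pi_l)$ as translation by $a_{2l-1}$ or $a_{2l}$. The other periods permute these copies freely. This gives (F4), with $C_0=q!$.
\end{proof}

\begin{pro}\label{step}
If there is a family of level $j<k$, then there is one of level $j+1$.
\end{pro}

\begin{proof}
Put $n=j+1$.

\medskip
\noindent\textit{Step 1: Matching the shapes of faces.}
Replace each $Y(w)$ by $Y(w)_Q$, as in Lemma \ref{standard}. The group $Q$ depends only on $b$. The cocycle $\sigma_n$ depends only on labels, and is trivial on flat edges. So this is again a family, with $\nu$, $b$ and $C_0$ multiplied by $|Q|$.

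\medskip
\noindent\textit{Step 2: Centers and mirror images.}
Suppose that $\pi v\in B(z,r_j)$. Define the \textit{center} $\beta_z(v)$ to be the lexicographically least position in the component of $\pi^{-1}B(z,r_j)$ containing $v$. By (F1) and (F3), the offset $\beta_z(v)-\beta(v)$ is bounded, and is determined by nearby letters. Enlarge $\rho$ so that it bounds both the offset and the range of this dependence.

For $\epsilon\in\{\pm1\}^d$, let $\epsilon w$ be the text $(\epsilon w)_i(s)=w_i(\epsilon_is)$. Replace $Y(w)$ by the disjoint union of the $2^d$ partial covers $Y(\epsilon w)$, with all positions \textit{and centers} in $Y(\epsilon w)$ multiplied coordinatewise by $\epsilon$. Reversing a word does not change its value, so this is again a family. The conclusion of Lemma \ref{standard} still holds, since the cover $F_Q$ does not depend on the text. Centers are still constant on components of $\pi^{-1}B(z,r_j)$. We have gained the following symmetry.
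\begin{itemize}
\item[$(**)$] If $w_i$ is constant, then each translation or reflection of the $i$-th coordinate of $\Z^d$ is induced by an automorphism of $Y(w)$ which preserves $\pi$ and the labels, and acts on centers as it does on positions.
\end{itemize}

\medskip
\noindent\textit{Step 3: Boxes.}
Let $t=4\rho(q+1)$. In each coordinate, form a new alphabet whose letters are the old words
$$0^t,\qquad 0^tx,\qquad 0^tx^m\qquad(x\text{ an old letter}),$$
with $0^t$ as distinguished letter. Their values generate $P_l$. As $m\to\infty$, the direction of $\vv(0^tx^m)$ tends to that of $\vv(x)$. So we can fix $m$ so that the new alphabets are ample.

A new text spells an old text $w$, where we start the new letter of index 0 at the place 0. We work in $Y(w)$, and keep the old positions until Step 5. In every new letter, and for each $\kappa\in\{1,\dots,q\}$, put a \textit{cut of index $\kappa$} just after the first $4\rho\kappa$ old letters. Cuts in the same coordinate are at least $4\rho$ apart, and the $4\rho$ letters on each side of a cut are all $0$. The cuts of index $\kappa$, in all coordinates, divide $\Z^d$ into \textit{boxes of index $\kappa$}, of bounded size.

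If $\pi v\in B(z,r_j)$, let $J_z(v)$ be the box of index $\lambda_v(z)$ which contains $\beta_z(v)$. By (P1), $J_z$ is constant on each component of $\pi^{-1}B(z,r_j)$. By \eqref{S}, it is therefore constant on each face of type $(W,\lambda)$, for every $z\in S(W)$.

\medskip
\noindent\textit{Step 4: Counting.}

\medskip
\noindent\textit{Claim:} Fix a type $(W,\lambda)$, and for each $z\in S=S(W)$ a box $J_z$ of index $\lambda(z)$. Let $x$ be a vertex of $N(W)$. The number of vertices $v$ over $x$, with $\lambda_v|_S=\lambda$ and $J_z(v)=J_z$ for all $z\in S$, does not depend on $x$.

\medskip
\noindent\textit{Proof of claim:}
Write $J_z=\prod_iI_{z,i}$. For each coordinate $i$, consider two conditions on the vertices $v$ over $x$ with $\lambda_v|_S=\lambda$:
\begin{align*}
(C_i)&:\quad \beta_z(v)_i\in I_{z,i}\ \text{ for all }z\in S;\\
(B_i)&:\quad \beta(v)_i\in I_{z,i}\ \text{ for all }z\in S.
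\end{align*}
We want the number satisfying every $(C_i)$. By (F2) and \eqref{S}, the number satisfying every $(B_i)$ is the sum of $\nu(p)$ over $p\in\bigcap_zJ_z$, divided by the number of labelings of $S$. This does not depend on $x$. So it is enough to show that we can replace $(C_i)$ by $(B_i)$, one coordinate at a time, without changing the count.

Fix $i$, and impose one of the two conditions in each other coordinate. Only finitely many of the remaining vertices have a given value of $\beta(v)_i$. The conditions $(C_i)$ and $(B_i)$ can differ only if $\beta(v)_i$ is within $\rho$ of a cut at an end of some $I_{z,i}$. Consider one such cut, between $u$ and $u+1$, and the vertices with $u-\rho<\beta(v)_i\le u+\rho$. Since $\lambda$ is injective, only one $z\in S$ has boxes with the index of this cut. For $z'\ne z$, the numbers $\beta_{z'}(v)_i$ and $\beta(v)_i$ lie in $I_{z',i}$ either for all these vertices or for none. If for none, neither condition holds near this cut. So we may assume that only $z$ matters.

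For $s$ in this range, let $f(o)$ be the number of our vertices with $\beta(v)_i=s$ and $\beta_z(v)_i=s+o$. By locality, $f(o)$ is unchanged if we replace $w_i$ by the constant word $0$. The symmetries in $(**)$ preserve the conditions imposed in the other coordinates. Therefore $f(o)$ is independent of $s$, and $f(o)=f(-o)$. It follows that
\begin{align*}
\#\{v:\beta(v)_i\le u<\beta_z(v)_i\}&=\sum_{o>0}o\,f(o)\\
&=\sum_{o>0}o\,f(-o)=\#\{v:\beta_z(v)_i\le u<\beta(v)_i\}.
\end{align*}
Thus as many vertices are gained at this cut as are lost. This proves the claim.

\medskip
\noindent\textit{Step 5: Gluing.}
Sort the faces into \textit{classes}, according to the type $(W,\lambda)$, the component $F$ of $W^\lambda$ which they cover, and the boxes $(J_z)_{z\in S(W)}$. Fix a vertex $e$ of $F$. Each face in the class is isomorphic to $F_Q$, and so has the same number of vertices $(v,e)$ over $e$. Applying the claim to $x=e^-$ and $x=e^+$, we see that the class has the same finite number of faces on the two sides. Pair them off by isomorphisms.

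The pairing can be chosen equivariantly, because $\G$ acts freely on types. It can also be chosen locally. Indeed, the positions in a class are all within $\rho$ of any one of its boxes. So its faces are determined by the new letters in a window of bounded size, around the box $J_z$ with $\lambda(z)$ least. Up to $\G$ and translation of the window, only finitely many situations occur, and we fix one pairing for each.

Lemma \ref{glue} now gives a partial cover $Y'$ of level $n$. Define the new position of a vertex to be the tuple of indices of the new letters containing its old position. The displacement within these letters becomes part of its name. Then (F1) holds by the choice of pairing. Condition (F2) follows by summing over old positions and restricting labels. Condition (F4) concerns only vertices and flat edges, and is unaffected, since a periodic new text spells a periodic old text with the same values.

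It remains to check (F3). Consider a component of the preimage of $B(z,r_n)$ in $Y'$. The function $J_z$ is constant along its old edges. A new edge in it lies over an edge of $B(z,r_n)$ dual to some wall $W$. Then $z\in S(W)$, so $J_z$ takes the same value at the two ends, by the definition of a class. Thus $J_z$ is constant on the component, and all its old positions are within $\rho$ of one box. Since boxes, balls and $\nu$ are bounded, so is the component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{start} and Proposition \ref{step}, there is a family of level $k$. If $L$ is large, then by Lemma \ref{ample} each basis vector $a_i$ is the value of a word. Let $w$ be the text obtained by repeating these words. Then $Y(w)/(\G\times\Gamma)$ is the 1-skeleton of a finite cover of $\overline Z$. By (F4), any component $\overline Y$ of this cover has degree at most $C_0\prod_l[P_l:\Lambda_l]$, and gives a cover of $M$ satisfying a.

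For b, choose a vertex $v$ of $Y(w)$ which projects into $\overline Y$, and lies over an end of an edge dual to a wall $W$. Let $n$ be the color of $W$ according to $\lambda_v$. The cocycle $\sigma_n$ is invariant under $\G\times\Gamma$. So it defines a homomorphism $\sigma:\pi_1\overline Y\to R$, which kills all peripheral subgroups. A loop in $W$ gives a loop of side paths in $N(W)$. By (F3), the loops in some finite-index subgroup of $\pi_1W$ lift at $v$ to closed loops, and on these $\sigma$ reads the tags. By Lemma \ref{completion}, the image of $\sigma$ therefore contains a closed hyperbolic surface group.

The Coxeter group $R$ has a finite-index subgroup $R'$ which embeds in a right-angled Artin group \cite{HW2}. Pass to the cover of $\overline Y$ corresponding to $\sigma^{-1}(R')$. This multiplies the degree by at most $[R:R']$, and the boundary tori lift homeomorphically. The image of its fundamental group is a non-abelian subgroup of a right-angled Artin group. Every such subgroup maps onto $F_2$, by \cite{AM}.
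\end{proof}

\section{Computations: slopes}

For a slope $\alpha\in\Z^2$ and an integer $\ell\ge1$, put
$$\Lambda(\alpha,\ell)=\{x\in\Z^2:\det(\alpha,x)\equiv0\bmod\ell\}.$$
This subgroup contains $\alpha$, and has index $\ell$ because $\alpha$ is primitive. Let $L\geq 2$ be a constant for which Theorem \ref{main} holds, and large enough that fillings along slopes longer than $L$ are hyperbolic \cite{T}. Let $\mathcal F$ be the set of non-zero vectors of length at most $L$. Let $u_n=\lcm(1,\dots,n)$. We use Chebyshev's estimates, in the form $2^{n-1}\le u_n\le 3^n$.

\begin{proof}[Proof of Theorem \ref{fill}]
Suppose that $|\alpha|>L$. Since $\alpha$ is primitive, it is not parallel to any vector of $\mathcal F$. So the integer
$$m=\prod_{x\in\mathcal F}|\det(\alpha,x)|$$
satisfies $1\le m\le|\alpha|^{2|\mathcal F|}$. Let $\ell$ be the least positive integer not dividing $m$. Then $u_{\ell-1}$ divides $m$, so
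$$\ell\le2+2|\mathcal F|\log_2|\alpha|.$$
The subgroup $\Lambda(\alpha,\ell)$ contains no vector of $\mathcal F$.

Do this for each $\alpha_l$, and let $\widetilde M$ be the cover given by Theorem \ref{main}. Every lift of $\alpha_l$ to $\partial\widetilde M$ is closed. So $\widetilde M\to M$ extends to an unbranched cover of $M(\alpha_1,\dots,\alpha_c)$ of the same degree. By part b of Theorem \ref{main}, the fundamental group of this cover maps onto $F_2$.
\end{proof}

\begin{lem}\label{tail}
Let $M$ be a hyperbolic knot manifold. There is a $c_1>0$ such that, for large $n$, the slopes with $h^*(M(\alpha))>n$ have upper density at most $e^{-c_1n}$.
\end{lem}

\begin{proof}
Let $C$ be as in Theorem \ref{main}. Suppose that $|\alpha|>L$ and $h^*(M(\alpha))>n$. By the previous proof, $\Lambda(\alpha,\ell)$ meets $\mathcal F$ for every prime $\ell$ with $L<\ell\le n/C$. So the image of $\alpha$ in $\mathbb P^1(\Z/\ell)$ is one of at most $|\mathcal F|$ fixed points. Slopes are equidistributed in $\mathbb P^1(\Z/m)$ for each $m$. Hence the upper density is at most the product of $|\mathcal F|/(\ell+1)$ over these primes. By the prime number theorem, this product is $e^{-(1+o(1))n/C}$.
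\end{proof}

\section{Example}

Let $M$ be the exterior of the figure-eight knot, which is a small once-punctured torus bundle \cite{T}. More generally, $M$ may be any small hyperbolic knot exterior in $S^3$. Let $\mu$ and $\lambda$ be the meridian and longitude.

\begin{proof}[Proof of Theorem \ref{sharp}]
The upper bounds follow from Theorem \ref{fill} and Lemma \ref{tail}, since $h$ is finite on the finitely many hyperbolic fillings which these omit.

Let $\alpha=s\mu+t\lambda$ be a slope with $u_n$ dividing $t$, and let $\pi_1M(\alpha)$ act on at most $n$ points. Then $\lambda^t$ acts trivially, and hence so does $\mu^s$. The order of the permutation $\mu$ also divides $u_n$, which is prime to $s$. So $\mu$ acts trivially. Since $\mu$ normally generates $\pi_1M$, the action is trivial. Thus $M(\alpha)$ has no connected cover of degree between 2 and $n$.

By Hatcher \cite{H}, $M$ has only finitely many boundary slopes. Since $M$ is small, all but finitely many fillings are non-Haken. So $h(M(\alpha))>n$ for all slopes of the above form, outside a finite set independent of $n$.

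Taking $\alpha=\mu+u_n\lambda$, for which $\log|\alpha|=O(n)$, gives the lower bound in a. The slopes of the above form have density $1/|\mathbb P^1(\Z/u_n)|\ge u_n^{-2}\ge 9^{-n}$, which gives the lower bound in b.
\end{proof}

\section{Manifolds of bounded volume}

\begin{proof}[Proof of Theorem \ref{volume}]
Otherwise, there is a sequence $N_n$ of volume at most $V$ along which $h^*(N_n)/(1+\diam N_n)^V$ tends to infinity. Since $h^*$ is finite \cite{A1}, we may assume that the $N_n$ are distinct. By the J\o rgensen--Thurston theorem (\cite{T}, \cite[Chapter E]{BP}), after passing to a subsequence we have $N_n=M(\alpha_1^n,\dots,\alpha_c^n)$. Here $M$ is a fixed cusped hyperbolic manifold of volume at most $V$, and $|\alpha_l^n|\to\infty$ for each $l$. By Adams \cite{Ad}, $c\le V$.

For large $n$, the core of the $l$-th filling is a geodesic of length comparable to $|\alpha_l^n|^{-2}$ \cite{NZ}. A closed geodesic of small length $\varepsilon$ has an embedded tube of radius at least $\frac12\log(1/\varepsilon)-O(1)$ \cite{Me}. Thus $\log|\alpha_l^n|\le\diam N_n+O(1)$. Theorem \ref{fill} now gives $h^*(N_n)=O((1+\diam N_n)^c)$, a contradiction.
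\end{proof}

\end{document}
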